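\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{condition}[definition]{Condition}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\m}{\mathfrak m}
\newcommand{\fv}{\mathfrak v}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\tV}{\widetilde V}
\newcommand{\dd}{\partial}

\title{Quasi-projective moduli spaces of isolated hypersurface singularities}
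\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{2}
\maketitle

\begin{abstract}
We prove that the right equivalence classes of complex function germs in $n$ variables with Milnor number $\mu$ form a quasi-projective variety, for all $n$ and $\mu$. Hertling had constructed this moduli space as a complex analytic space. We also prove that contact equivalence classes form a quasi-projective variety once the Milnor number and the Tjurina spectrum are fixed. This extends a theorem of Greuel, Hertling and Pfister from semiquasihomogeneous germs with fixed principal part to all isolated hypersurface singularities. Both moduli spaces are geometric quotients by non-reductive groups of jets.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\cO=\C\{x_1,\dots,x_n\}$ with $n\geq2$, and let $\m$ be its maximal ideal. For $f\in\m^2$, let $J_f$ be the Jacobian ideal and $A_f=\cO/J_f$ the Milnor algebra. Fix $\mu\geq1$ and $k\geq\mu+1$, and consider the \emph{$\mu$-constant stratum}
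\[
S=\{f\in\m^2/\m^{k+1}:\dim A_f=\mu\}
\]
with its reduced structure. The \emph{right group} $R=\mathrm{Aut}(\cO/\m^{k+1})$ and the \emph{contact group} $K=(\cO/\m^{k+1})^\times\rtimes R$ act on $S$. By finite determinacy, the $R$-orbits are the classes of function germs up to coordinate change, and the $K$-orbits are the isomorphism classes of hypersurface germs. The moduli problem asks for quotients by these groups, with suitable discrete invariants fixed. Neither group is reductive, and the stabilisers have positive dimension.

For plane branches the problem goes back to Zariski \cite{Zar}; see \cite{HH} for their classification. Laudal and Pfister \cite{LP} developed a general local theory. Greuel, Hertling and Pfister \cite{GHP} proposed to construct moduli spaces for isolated hypersurface singularities of any dimension, and did so for semiquasihomogeneous germs with fixed principal part. For contact equivalence they fix the Hilbert function of the Tjurina algebra, since fixing only its dimension gives non-separated orbit spaces. For arbitrary germs, Hertling proved that $S/R$ exists as an analytic geometric quotient (\cite[Theorem 13.15]{He02}, \cite{He11}). To our knowledge it was not known whether this quotient is algebraic, and no counterpart for contact equivalence was known.

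In Section \ref{sec:right} we prove that $S$ has a quasi-projective geometric quotient by $R$ (Theorem \ref{thm:right}). The Brieskorn lattice is used twice. It shows that isomorphisms of Milnor algebras specialise, which gives a separated algebraic quotient. It also defines a quasi-finite map from this quotient to an affine bundle over a mixed period image, and such images are quasi-projective by Bakker, Brunebarbe and Tsimerman \cite{BBT}. The period map, and the discreteness of its fibres, are due to M.~Saito \cite{Sa91} and Hertling \cite{He99}. As a consequence, quasi-smooth hypersurfaces in any weighted projective space, other than linear cones, have quasi-projective moduli (Corollary \ref{cor:weighted}). Bunnett \cite{Bun} obtained this in Cartier degrees under a hypothesis on unipotent stabilisers.

In Section \ref{sec:contact} we prove our main result (Theorem \ref{thm:contact}): every locus in $S$ on which the Tjurina spectrum of \cite{JKSY} is constant has a quasi-projective geometric quotient by $K$. For semiquasihomogeneous germs this invariant is the Hilbert function used in \cite{GHP}. We use a technique from the theory of graded unipotent actions \cite{GP,BDHK,Qia}: graded pieces of constant rank define a map to Grassmannians, and functions dual to the infinitesimal action cut out slices over its charts (cf. \cite[Lemma 4.7.5]{Dix}, \cite[\S2]{Qia}). A general singularity has no weights, and the units do not act on $S/R$. We replace the weights by the $V$-filtration, and the group action by complete vector fields obtained from the microlocal $V$-filtration (Proposition \ref{prop:fields}).

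Varieties are reduced and separated, but possibly reducible. We do not consider non-reduced structures on the moduli spaces.

\section{Moduli for right equivalence}\label{sec:right}

Raising $k$ multiplies $S$ by an affine space, whose fibres lie in $R$-orbits. The existence of our quotients is therefore independent of $k$, and we assume $k\geq(n+2)(\mu+1)$. We identify jets with polynomials of degree at most $k$. The groups $R$ and $K$ are connected, so from now on $S$ denotes one connected component of the stratum.

\subsection{Brieskorn lattices}

\subsubsection{Lattices in families}

Let $H_f$ be the middle cohomology of the Milnor fibre of $f$, with its mixed Hodge structure and monodromy $T=T_sT_u$. Put $N=\log T_u$. The \emph{Brieskorn lattice} $H''_f=\Omega^n/df\wedge d\Omega^{n-2}$ carries the operators $t[\omega]=[f\omega]$ and $z=\dd_t^{-1}$, where $z[d\eta]=[df\wedge\eta]$. We recall the following from \cite{SS,Var,He02}, with the indexing of \cite[\S1.2]{JKSY}.

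\begin{itemize}
\item[(B1)] The asymptotic expansion of $\omega/df$ has components in spaces $C^\alpha$, $\alpha>0$. Here $C^\alpha$ is a copy of the $e^{-2\pi i\alpha}$-eigenspace of $T_s$, on which $\dd_tt=\alpha-N/2\pi i$. The operators $t$ and $z$ map $C^\alpha$ isomorphically to $C^{\alpha+1}$. The $V$-filtration is the decreasing filtration by $\alpha$.
\item[(B2)] We have $H''_f/zH''_f=\Omega_f:=\Omega^n/J_f\Omega^n$, which is free of rank one over $A_f$. Moreover $V^n\subseteq zH''_f$.
\item[(B3)] Put $\Phi^\alpha=\Gr_V^\alpha H''_f\subseteq C^\alpha$. For $0<\alpha\leq1$, the spaces $\dd_t^j\Phi^{\alpha+j}$ form the Hodge filtration $F^{n-1-j}$ on $C^\alpha$. The dimensions of the spaces $\Gr_V^\alpha\Omega_f=\Phi^\alpha/z\Phi^{\alpha-1}$ define the \emph{spectrum}.
\item[(B4)] In a holomorphic $\mu$-constant family $(f_a)$, the spaces $H_{f_a}$ form a local system with flat $T$, the spectrum is locally constant, and the expansions are holomorphic in $a$. In a flat trivialisation,
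\begin{equation}\label{eq:GM}
\dd_a[\omega_a]=[\dd_a\omega_a]-\dd_t[(\dd_af_a)\,\omega_a].
\end{equation}
\end{itemize}

Put $E=\bigoplus_{0<\alpha<n}C^\alpha$. Let $\sigma:\Omega^n\to E$ be the truncated expansion, and let $\Lambda$ be its image. By (B2), $\Lambda$ determines $H''_f$, and $\Lambda/z\Lambda=\Omega_f$.

Since $\m^\mu\subseteq J_f$, induction on $j$ gives $[\m^{j(\mu+1)}\Omega^n]\subseteq z^jH''_f\subseteq V^{>j}$. By \eqref{eq:GM} and our choice of $k$, the map $\sigma$ is constant along a segment joining two germs with the same $k$-jet. Hence an element $\varphi\in R$ carrying $f\in S$ to $g\in S$ induces an isomorphism $H_f\cong H_g$ that commutes with $T$ and sends $\sigma_f(\omega)$ to $\sigma_g(\varphi^*\omega)$. This isomorphism is flat in families of triples $(f,g,\varphi)$.

\begin{lemma}[cf. \cite{Sa91}]\label{lem:torelli}
In a $\mu$-constant family over a connected manifold, $\Lambda$ is locally constant if and only if $\dd_af_a\in J_{f_a}$ at all points and in all directions. In that case all members are right equivalent.
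\end{lemma}
\begin{proof}
By \eqref{eq:GM}, $\Lambda$ is locally constant if and only if $[(\dd_af_a)\omega]\in zH''_{f_a}$ for all $\omega$. This proves the first assertion. For the second, restrict to a disc. The Milnor algebras form a vector bundle, so $\dd_af_a=\xi_af_a$ for a holomorphic family of vector fields $\xi_a$. The flow of $-\xi_a$ trivialises the family. It fixes the origin, because the critical point is isolated.
\end{proof}

\subsubsection{The period map}

We use the following result.

\begin{theorem}[{\cite[Theorem 1.1 and \S\S2.3--2.4]{BBT}}]\label{thm:BBT}
Let a connected variety $X$ carry an admissible graded-polarised variation of integral mixed Hodge structure, with classifying space $D$. Let $\Gamma$ be its monodromy group, or an arithmetic group containing it. Then the closure $Y$ of the image of $X$ in $\Gamma\backslash D$ is a quasi-projective variety, and $X\to Y$ is algebraic. The flat bundle and the Hodge filtration have natural algebraic structures on $X$, and on $Y$ if $\Gamma$ is torsion-free. These are compatible with pull-back and agree with Deligne's on smooth varieties.
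\end{theorem}

By Lemma \ref{lem:admissible}, this applies to the variation $H$ on $S$, and $\Lambda$ is an algebraic subbundle of $E$. Let $\Gamma$ be the monodromy group. Choose a torsion-free normal subgroup $\Gamma'$ of finite index, put $G=\Gamma/\Gamma'$, and let $S'\to S$ be the corresponding $G$-cover. Let $Y'\subseteq\Gamma'\backslash D$ be the closure of the period image of $S'$. The group $G$ acts on $Y'$, algebraically by Lemma \ref{lem:gaga}. Since $T$ commutes with $\Gamma$, the bundles $\Phi^\alpha\subseteq C^\alpha$ descend to $G$-equivariant algebraic bundles on $Y'$.

Let $Z'\to Y'$ parametrise the subspaces $\Lambda\subseteq E$ with $\Gr_V\Lambda=\Phi:=\bigoplus_{\alpha<n}\Phi^\alpha$. Locally on $Y'$, choose a graded complement $U$ to $\Phi$ in $E$. These subspaces are then the graphs of the maps $\Phi\to U$ that strictly raise degrees. So $Z'\to Y'$ is affine. Put $Y=Y'/G$ and $Z=Z'/G$. These are quasi-projective, $Z\to Y$ is affine, and $f\mapsto\Lambda_f$ defines a morphism
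\[
\BL:S\to Z.
\]

\begin{proposition}\label{prop:fibres}
The morphism $\BL$ is $R$-invariant, and each fibre is a finite union of $R$-orbits.
\end{proposition}
\begin{proof}
Orbits are connected, with tangent spaces contained in $J_f$. So Lemma \ref{lem:torelli} gives invariance. A fibre is a finite union of connected smooth locally closed subvarieties. By the same lemma, each of them lies in one orbit.
\end{proof}

\subsection{Removing the connected stabilisers}

We replace the action of $R$ by a groupoid with the same orbits and finite stabilisers. It remembers $f$ only modulo $J_f^2$, as in Joyce's d-critical structures \cite{Joy}.

The spaces $A_f$ and $\cO/J_f^2$ have dimensions $\mu$ and $(n+1)\mu$, so they form vector bundles on $S$. Note that $\m^k\subseteq J_f^2\subseteq\m J_f$.

\begin{definition}
Let $\cG$ be the scheme of triples $(f,g,\phi)$, where $f,g\in S$ and $\phi:A_f\to A_g$ is an isomorphism of augmented algebras such that
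\begin{equation}\label{eq:groupoid}
f(y_1,\dots,y_n)\equiv g\pmod{J_g^2}
\end{equation}
for lifts $y_i\in\m$ of $\phi(x_i)$.
\end{definition}

Since $(\dd_if)(y)\in J_g$, Taylor's formula shows that \eqref{eq:groupoid} is independent of the lifts. It follows that the condition is preserved by composition and inversion. Thus $\cG$ is a groupoid over $S$. It is closed in the scheme of isomorphisms between the two bundles of algebras, and hence affine over $S\times S$.

\begin{lemma}\label{lem:smooth}
The projections $\cG\to S$ are smooth. Every point $(f,g,\phi)$ of $\cG$ is induced by an element of $R$ carrying $f$ to $g$. In particular $\cG$ and $R$ have the same orbits.
\end{lemma}
\begin{proof}
A point $(f,g,\phi)$ determines a surjection $q:\cO\to A_g\to A_f$ through $\phi^{-1}$. The pairs $(f,q)$ form an open subset of the vector bundle with fibres $(\m A_f)^n$. Locally on this subset, lift $q$ to a family of automorphisms $\psi\in R$. The remaining conditions on $g$ say that $\psi(g)$ belongs to
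\[
\mathcal U_f=\{h\in f+J_f^2:J_h=J_f\}\subseteq\m^2/\m^{k+1}.
\]
For $h\in f+J_f^2$ we always have $J_h\subseteq J_f$, and equality is an open condition by Nakayama's lemma. So these data form a scheme smooth over $S$. It is reduced, so its map $g$ factors through $S$, and it is therefore $\cG$.

The group of automorphisms congruent to the identity modulo $J_f$ acts on $\mathcal U_f$. Its orbit through $h$ has tangent space $J_fJ_h=J_f^2$, and so is open. As $\mathcal U_f$ is irreducible, the action is transitive. We can therefore change $\psi$, without changing $q$, so that $\psi(g)=f$.
\end{proof}

\begin{proposition}\label{prop:finite}
The morphism $\cG\to S\times S$ is finite.
\end{proposition}
\begin{proof}
It is affine, so it suffices to prove properness. Let $(f_a,g_a,\phi_a)$ be a morphism from a punctured smooth curve to $\cG$, such that $f_a$ and $g_a$ extend over the puncture. After a finite base change and shrinking the curve, Lemma \ref{lem:smooth} allows us to assume that $\phi_a$ is induced by an algebraic family $\varphi_a\in R$ carrying $f_a$ to $g_a$.

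Work on a small disc $\Delta$ around the puncture. The $\varphi_a$ give an isomorphism of local systems $H_f\cong H_g$ on $\Delta^*$. Both local systems extend to $\Delta$, so the isomorphism extends. The resulting isomorphism $E_f\cong E_g$ commutes with $z$. It matches the subbundles $\Lambda_f$ and $\Lambda_g$ over $\Delta^*$, hence over $\Delta$. We obtain an isomorphism of vector bundles
\[
\Theta:\Omega_f\to\Omega_g
\]
over $\Delta$, which equals $\varphi_a^*$ for $a\neq0$.

The bundles $A_f$ and $A_g$ are subbundles of $\mathrm{End}(\Omega_f)$ and $\mathrm{End}(\Omega_g)$. Conjugation by $\Theta$ matches them over $\Delta^*$, where it equals $\phi_a$. Hence $\phi_a$ extends to an isomorphism over $\Delta$. Condition \eqref{eq:groupoid} is closed, so the extension lies in $\cG$.
\end{proof}

\subsection{Statement and proof of the theorem on right equivalence}

\begin{theorem}\label{thm:right}
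The $\mu$-constant stratum has a geometric quotient $\pi:S\to M$ by $R$, and $M$ is a quasi-projective variety. The induced morphism $M\to Z$ is quasi-finite. If $\Pi\subseteq S$ is an $R$-stable locally closed subvariety, then $\pi(\Pi)$ is locally closed and $\Pi\to\pi(\Pi)$ is a geometric quotient.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:smooth} and Proposition \ref{prop:finite}, the stack $[S/\cG]$ is separated and Deligne--Mumford. By the Keel--Mori theorem \cite{KM}, it has a coarse space $M$, which is a separated algebraic space of finite type and a geometric quotient of $S$ by $\cG$. The schemes $\cG$ and $R\times S$ are reduced, so a function is invariant for either one exactly when it is constant on orbits. Thus $M$ is a geometric quotient by $R$.

By Proposition \ref{prop:fibres}, $\BL$ induces a quasi-finite morphism $M\to Z$. A separated quasi-finite morphism of algebraic spaces is quasi-affine, so $M$ is a quasi-projective variety. In characteristic zero, coarse spaces commute with base change and with passage to closed substacks. This gives the last assertion.
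\end{proof}

\begin{corollary}\label{cor:weighted}
Give $x_1,\dots,x_n$ positive weights $a_1,\dots,a_n$, and let $d>\max a_i$. The variety $S_d$ of weighted homogeneous polynomials of degree $d$ with an isolated singularity has a quasi-projective geometric quotient by the group of graded automorphisms of $\C[x]$.
\end{corollary}
\begin{proof}
The Milnor number is constant on $S_d$, so $S_d\subseteq S$ for suitable $\mu$ and $k$. Consider the closed subgroupoid of $\cG|_{S_d}$ on which $\phi$ is graded. It is finite over $S_d\times S_d$. The proof of Lemma \ref{lem:smooth} applies with $(\m A_f)^n$ replaced by $\bigoplus_i(A_f)_{a_i}$, with $J_f^2$ replaced by its part of degree $d$, and with graded automorphisms. So this groupoid is smooth and has the required orbits, and \cite{KM} gives a separated geometric quotient.

This quotient maps quasi-finitely to $M$. Indeed, a tangent vector at $f$ to a smooth subvariety of a fibre of $S_d\to M$ has the form $\xi f$. Taking homogeneous parts, we may assume that $\xi$ has degree zero, so the vector is tangent to the orbit of graded automorphisms.
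\end{proof}

\section{Moduli for contact equivalence}\label{sec:contact}

Write $K=K^1\times\Gm$, where $K^1$ is generated by $R$ and the units with constant term $1$. We first construct the quotient by $K^1$, and then divide by the scalars.

\subsection{The constant Tjurina spectrum condition}

Following \cite{JKSY}, the \emph{Tjurina spectrum} of $f$ is the multiset in which $\alpha$ occurs $\dim\Gr_V^\alpha(\Omega_f/f\Omega_f)$ times.

\begin{condition}\label{cond}
The subvariety $\Sigma\subseteq S$ consists of all $f$ whose Tjurina spectrum is a given multiset.
\end{condition}

The spaces $V^\alpha\Omega_f$ form algebraic vector bundles on $S$. The condition fixes the dimensions of $V^\alpha\Omega_f+f\Omega_f$, so $\Sigma$ is locally closed. There are finitely many such strata.

\subsubsection{The microlocal $V$-filtration}

Let $\cB_f=\bigoplus_{j\geq0}\cO\,\dd_t^j\delta$ be the direct image of $\cO$ by the graph of $f$, so that
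\[
\dd_i(g\dd_t^j\delta)=(\dd_ig)\dd_t^j\delta-(\dd_if)g\dd_t^{j+1}\delta,\qquad
t(g\dd_t^j\delta)=fg\dd_t^j\delta-jg\dd_t^{j-1}\delta.
\]
It has the filtration $F_p$ by order in $\dd_t$, and the Kashiwara--Malgrange filtration $V$. Write $\beta=a+p$ with $0\leq a<1$ and $p\in\mathbb N$. The \emph{microlocal $V$-filtration} $\tV^\beta\subseteq\cO$ is the ideal of coefficients of $\dd_t^p\delta$ in elements of $F_p\cap V^a$; see \cite[\S1.3]{Sa16}. We need two known facts.

\begin{itemize}
\item[(V1)] The map $\varrho:\cB_f\to H''_f[\dd_t]$ given by $\sum g_j\dd_t^j\delta\mapsto\sum\dd_t^j[g_jdx]$ commutes with $t$ and $\dd_t$, and sends $V^a$ into $V^a$. The image of $\tV^\beta dx$ in $\Omega_f$ is $V^\beta\Omega_f$. See \cite[Proposition 1.4]{JKSY} and its proof.
\item[(V2)] For $0\leq a<1$, the filtered module $\Gr_V^a\cB_f$ underlies a mixed Hodge module supported at the origin. It therefore equals $L^a\otimes\C[\dd_1,\dots,\dd_n]$ with the tensor product filtration, where $L^a$ is the annihilator of $\m$. See \cite[3.2.6]{Sa88} and \cite[\S\S1.3, 2.3]{Sa16}.
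\end{itemize}

We have $\Gr^\beta_{\tV}\cO=\Gr^F_p\Gr_V^a\cB_f$, so (V2) gives the first inclusion below. Applying $\dd_tt$ gives the second.
\begin{equation}\label{eq:orders}
\m\tV^\beta\subseteq\tV^{>\beta},\qquad f\tV^\beta\subseteq\tV^{\beta+1}.
\end{equation}
By (V1) the same inclusions hold in $\Omega_f$. Let $\alpha_1$ be the smallest spectral number. Then $\tV^{\alpha_1}=\cO$ and $\tV^{>\alpha_1}=\m$. Hence $\Phi^{\alpha_1}$ is a line, spanned by the leading term $\varepsilon_0$ of $[dx]$.

By (V2) again, $\Gr_{\tV}\cO$ is a free module over a polynomial ring whose variables have degree one and act as $\dd_1f,\dots,\dd_nf$. Applying a non-zero linear form in these variables to the class of $1$, we see that for every vector field $\xi$,
\begin{equation}\label{eq:vanish}
\xi f\in\tV^{>\alpha_1+1}\quad\Longrightarrow\quad\xi(0)=0.
\end{equation}

For a unit $u$, define
\[
\iota_u:\cB_f\to\cB_{uf},\qquad g\dd_t^j\delta\mapsto u^jg\dd_t^j\delta.
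\]
Up to the factor $u$, this is transport by the automorphism $(x,t)\mapsto(x,ut)$, which preserves the divisor $t=0$. So $\iota_u$ is an $\cO$-linear isomorphism preserving $F$ and $V$. Thus $f$ and $uf$ have the same filtration $\tV$. They also have the same ideal $(f)+J_f$, so $\Sigma$ is $K$-stable.

\subsubsection{The map to Grassmannians}

Suppose $f\notin J_f$, and let $\rho+1$ be the $V$-order of $f\,dx$ in $\Omega_f$. By \eqref{eq:orders}, we have $\rho\geq\alpha_1$ and
\begin{equation}\label{eq:mf}
\m f\Omega_f=f\Omega_f\cap V^{>\rho+1}.
\end{equation}
This subspace has codimension one in $f\Omega_f$. For any $f\in S$, put
\[
\Psi^\beta_f=\dd_t\,\Gr_V^{\beta+1}(\m f\Omega_f)\subseteq\dd_t\Phi^{\beta+1}/\Phi^\beta\subseteq C^\beta/\Phi^\beta.
\]
By \eqref{eq:mf}, the number $\rho$ and the dimensions $d_\beta=\dim\Psi^\beta_f$ are determined by the spectrum and the Tjurina spectrum. They are therefore constant on $\Sigma$.

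Let $B'\to Y'$ be the fibre product, over all $\beta$, of the Grassmann bundles of $d_\beta$-dimensional subspaces of $\dd_t\Phi^{\beta+1}/\Phi^\beta$. Put $B=B'/G$, and let $\Sigma'\subseteq S'$ be the preimage of $\Sigma$. Since $\Sigma'$ is reduced and the ranks are constant, the $\Psi^\beta$ define a $G$-equivariant morphism $\Sigma'\to B'$. We obtain
\[
b:\Sigma\to B.
\]
As $f\Omega_f=(t\Lambda+z\Lambda)/z\Lambda$, equation \eqref{eq:mf} shows that $\Lambda$ determines the $\Psi^\beta$. Hence $b$ is $R$-invariant.

\subsection{Complete vector fields along the units}

Let $\fv\cong\m/\m^{k+1}$ be the space of polynomials of degree at most $k$ vanishing at the origin. Fix $f\in\Sigma$, put $f_v=e^vf$ for $v\in\fv$, and trivialise the local system $H$ over $\fv$.

\begin{proposition}\label{prop:fields}
In this trivialisation:
\begin{itemize}
\item[(1)] The spaces $\Phi^\alpha$ and the vector $\varepsilon_0$ are independent of $v$.
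\item[(2)] For each $\varepsilon\in\Psi^\beta_f$ there is a complete holomorphic vector field $X$ on $\fv$ such that, for all $v\in\fv$ and all $g\in1+\m$,
\[
\dd_t[(Xf_v)\,g\,dx]\equiv\varepsilon\pmod{H''_{f_v}+V^{>\beta}}.
\]
\item[(3)] The spaces $\Psi^\beta$ are independent of $v$.
\end{itemize}
In particular $b$ is $K^1$-invariant.
\end{proposition}
\begin{proof}
(1) The derivative of $f_v$ in a direction $w\in\fv$ is $wf_v$. By \eqref{eq:orders}, multiplication by $wf_v$ maps $V^\alpha\Omega_{f_v}$ into $V^{>\alpha+1}\Omega_{f_v}$. By \eqref{eq:GM}, the derivative of a section of $\Lambda\cap V^\alpha$ therefore lies in $V^\alpha\cap(\Lambda+V^{>\alpha})$. Its component in $C^\alpha$ lies in $\Phi^\alpha$, so $\Phi^\alpha$ is constant. Similarly $\dd_w[dx]=-\dd_tt[w\,dx]\in V^{>\alpha_1}$, so $\varepsilon_0$ is constant.

(2) We may assume $\varepsilon\neq0$, so that $\beta>\alpha_1$. Choose $h\in\m$ such that the class of $hf\,dx$ lies in $V^{\beta+1}\Omega_f$ and has symbol $z\varepsilon$. Write $\beta+1=a+p$ with $0\leq a<1$. By (V1), there are a vector field $\xi$ and an element
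\[
P=\sum_{j=0}^pg_j\dd_t^j\delta\in V^a\cB_f\qquad\text{with}\qquad g_p=hf+\xi f.
\]
By (V2), we can subtract from $P$ a sum $\sum_i\dd_iP_i$ with $P_i\in F_{p-1}\cap V^a$, so that the class of $P$ lies in $L^a$. This changes $g_p$ by an element of $J_f$, which we absorb into $\xi$. So we may assume
\begin{equation}\label{eq:killed}
\m P\subseteq V^{>a}\cB_f.
\end{equation}
Both $g_p$ and $hf$ lie in $\tV^{>\alpha_1+1}$. Hence $\xi(0)=0$ by \eqref{eq:vanish}.

Put $P_v=\iota_{e^v}P=\sum_je^{jv}g_j\dd_t^j\delta$. By \eqref{eq:GM}, for $w\in\fv$,
\[
\dd_w\varrho(P_v)=\sum_j\dd_t^j[jwe^{jv}g_jdx]-\sum_j\dd_t^{j+1}[wf_ve^{jv}g_jdx]=-\dd_tt\,\varrho(wP_v).
\]
By \eqref{eq:killed}, this lies in $V^{>a}$. So the element $z^p\varrho(P_v)\in H''_{f_v}\cap V^{\beta+1}$ has constant component in $C^{\beta+1}$. Its class in $\Omega_{f_v}$ is $e^{pv}g_pdx$, whose symbol at $v=0$ is $z\varepsilon$. Using \eqref{eq:orders}, we conclude that for every $v$ and every $u\in1+\m$, the class of $ug_pdx$ lies in $V^{\beta+1}\Omega_{f_v}$ and has symbol $z\varepsilon$.

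Since $\xi(0)=0$, the formula
\[
X(v)=h-\xi(v)\pmod{\m^{k+1}}
\]
defines a vector field on $\fv$. It is affine-linear, hence complete. As $\m^{k+1}\subseteq J_{f_v}$, we have
\[
Xf_v\equiv(h-\xi v)f_v=e^vg_p-\xi f_v\equiv e^vg_p\pmod{J_{f_v}}.
\]
This proves (2).

(3) We have $Xf_v\in\m f_v$, so (2) gives $\Psi^\beta_f\subseteq\Psi^\beta_{f_v}$. Both spaces have dimension $d_\beta$.
\end{proof}

\subsection{Slices}

Let $B_0\subseteq B$ be an affine open subset, with preimages $B_0'\subseteq B'$, $\Sigma_0\subseteq\Sigma$ and $\Sigma_0'\subseteq\Sigma'$. Since $B_0'$ is affine and $G$ is finite, we can choose on $B'_0$ equivariant decompositions $C^\beta=\Phi^\beta\oplus U^\beta$ and equivariant projections
\[
U^\beta\cong C^\beta/\Phi^\beta\longrightarrow\Psi^\beta.
\]
Put $U=\bigoplus_\beta U^\beta$ and $\Psi=\bigoplus_\beta\Psi^\beta$. The leading term of an element of $\Lambda$ lies in $\Phi$, so
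\begin{equation}\label{eq:U}
U\cap(\Lambda+V^{>\beta})\subseteq V^{>\beta}.
\end{equation}

For $f\in\Sigma_0'$, the space $\Lambda_f$ is the graph of a map $\Phi\to U$ that strictly raises degrees. It thus contains a unique element
\[
\zeta=\varepsilon_0+\sum_{\beta>\alpha_1}\zeta_\beta,\qquad\zeta_\beta\in U^\beta.
\]
This element has the form $\sigma(g\,dx)$ with $g\in1+\m$. Let $\gamma(f)\in\Psi$ be the projection of $\sum\zeta_\beta$. Then $\gamma$ is a $G$-equivariant algebraic section of $\Psi$ on $\Sigma'_0$. Its zero set descends to a closed subvariety $\Pi\subseteq\Sigma_0$. The vanishing of $\gamma$ depends only on the point of $Z'\times_{Y'}B'$, so $\Pi$ is $R$-stable.

\begin{lemma}\label{lem:slice}
For $f\in\Sigma_0'$, the map $\fv\to\Psi_f$, $v\mapsto\gamma(f_v)$, is a submersion. Its zero fibre is non-empty, and the corresponding germs $f_v$ are all right equivalent.
\end{lemma}
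\begin{proof}
By Proposition \ref{prop:fields}, the point of $B'$ is constant along $\fv$. Hence so are $U$ and the projections, and all derivatives of $\zeta$ lie in $U$.

Choose a homogeneous basis $\varepsilon_1,\dots,\varepsilon_r$ of $\Psi_f$, with degrees $\beta_1\leq\dots\leq\beta_r$. Let $\gamma_1,\dots,\gamma_r$ be the coordinates of $\gamma$, and let $X_i$ be the vector field attached to $\varepsilon_i$ by Proposition \ref{prop:fields}. Regard $\varepsilon_i$ as an element of $U^{\beta_i}$. By \eqref{eq:GM} we have $X_i\zeta+\varepsilon_i\in\Lambda+V^{>\beta_i}$. By \eqref{eq:U}, this element lies in $V^{>\beta_i}$. Therefore
\[
X_i\gamma_j=-\delta_{ij}\qquad\text{for }j\leq i.
\]
So $\gamma$ is a submersion. Put $\fv_i=\{\gamma_1=\dots=\gamma_i=0\}$ and $\fv_0=\fv$. The flow of $X_i$ preserves $\fv_{i-1}$ and translates $\gamma_i$. It thus gives a biholomorphism $\fv_{i-1}\cong\C\times\fv_i$. Hence $\fv_r$ is a non-empty connected manifold.

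Let $w$ be tangent to $\fv_r$ at $v$, and suppose that $wf_v\notin J_{f_v}$. The class of $wf_v\,dx$ then has a symbol $z\varepsilon$ with $0\neq\varepsilon\in\Psi^\beta$ for some $\beta$. As above, $\dd_w\zeta+\varepsilon\in V^{>\beta}$, which contradicts $\dd_w\gamma=0$. So $wf_v\in J_{f_v}$, and Lemma \ref{lem:torelli} applies to the family over $\fv_r$.
\end{proof}

\begin{proposition}\label{prop:K1}
Under Condition \ref{cond}, there is a geometric quotient $\Sigma\to Q$ by $K^1$, and $b$ induces a quasi-affine morphism $Q\to B$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:slice}, each $K^1$-orbit in $\Sigma_0$ meets $\Pi$ in exactly one $R$-orbit. This defines a map of sets $r:\Sigma_0\to\pi(\Pi)$, whose fibres are the $K^1$-orbits.

We show that $r$ is a morphism. Consider the scheme
\[
I=\{(v,f)\in\fv\times\Sigma_0:\gamma(e^vf)=0\},
\]
defined on the cover $\Sigma'_0$ and descended to $\Sigma_0$. Its equations are fibrewise submersive, so $I\to\Sigma_0$ is smooth and surjective. In particular $I$ and $I\times_{\Sigma_0}I$ are reduced. The morphism $I\to\pi(\Pi)$ given by $(v,f)\mapsto\pi(e^vf)$ is constant on fibres. It therefore descends to a morphism on $\Sigma_0$, which is $r$.

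The restriction of $r$ to $\Pi$ is a geometric quotient by $R$, by Theorem \ref{thm:right}. Invariant open sets and invariant functions on $\Sigma_0$ are determined by their restrictions to $\Pi$. So $r$ is a geometric quotient by $K^1$. As $B_0$ varies, these quotients glue to a scheme $Q$ over $B$.

Finally, $\pi(\Pi)\to Z\times_YB_0$ is separated and quasi-finite, and its target is affine. So the preimage $\pi(\Pi)$ of $B_0$ in $Q$ is quasi-affine.
\end{proof}

\subsection{Quotienting by scalars}

The scalars act on $Q$. This action is algebraic, because $\Gm\times\Pi\to\Gm\times\pi(\Pi)$ is again a geometric quotient by $R$. In the flat trivialisation along $s\mapsto e^sf$, equation \eqref{eq:GM} gives
\begin{equation}\label{eq:scale}
\sigma_{e^sf}=\exp(-s\,\dd_tt)\,\sigma_f.
\end{equation}
On $C^\beta$, this operator is $e^{-s\beta}\exp(sN/2\pi i)$. Taking $s=2\pi i$ shows that $T\in\Gamma$. We may compose the action with $c\mapsto c^m$, $m\neq0$, without changing its orbits.

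\begin{lemma}\label{lem:weights}
Assume that $f\notin J_f$ on $\Sigma$. After such a reparametrisation, there is a $\Gm$-invariant quasi-affine morphism $Q\to B^\flat$ to a quasi-projective variety, with the following property. Locally over $B^\flat$, the semi-invariant functions of positive weight on $Q$ have no common zero.
\end{lemma}
\begin{proof}
\emph{Case $N=0$.} The operator in \eqref{eq:scale} is a scalar on each $C^\beta$. Hence $b$ is $\Gm$-invariant, and we take $B^\flat=B$. Over $B_0$ we have
\[
(\dd_tt-\alpha_1)\zeta=\sum_\beta(\beta-\alpha_1)\zeta_\beta\in U.
\]
Modulo $\Lambda$ this element has order exactly $\rho$, because $\zeta$ generates $\Omega_f$. By \eqref{eq:U}, it follows that $\rho>\alpha_1$ and $\zeta_\rho\neq0$. So $\varepsilon_0\mapsto\zeta_\rho$ defines a nowhere vanishing section $\kappa$, over $\Sigma_0'$, of the pull-back of the $G$-bundle $\mathrm{Hom}(\Phi^{\alpha_1},U^\rho)$ on $B_0'$.

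The section $\kappa$ is locally constant along $R$-orbits, since $\Lambda$ is. It is constant along $\fv$, because \eqref{eq:GM}, \eqref{eq:mf} and \eqref{eq:U} give $\dd_w\zeta\in V^{>\rho}$. Scaling $f$ by $e^s$ multiplies $\kappa$ by $e^{s(\alpha_1-\rho)}$. Now consider the $G$-invariant functions on the total space of this bundle that are homogeneous of positive degree on its fibres. They have no common zero off the zero section. Composed with $\kappa$, they give semi-invariant functions on $Q$ over $B_0$ with no common zero, and all their weights are negative. Inverting the action finishes this case.

\emph{Case $N\neq0$.} Choose $m>0$ with $T_s^m=1$ and $T^m\in\Gamma'$. The action $c\cdot f=c^mf$ lifts to $S'$ and commutes with $G$. By \eqref{eq:scale}, it is compatible with the holomorphic action on $Y'$ given by
\[
e^s\cdot F=\exp(msN/2\pi i)F.
\]
The operators $\exp(-ms\,\dd_tt)$ lift this action to the bundles $\Phi^{\beta+1}/z\Phi^\beta$. On $S'$ the lift is the tautological action on $\Gr_V^{\beta+1}\Omega_f$. So all these actions are algebraic, by Lemma \ref{lem:gaga}. Thus $G\times\Gm$ acts on $B'$, and $Q\to B$ is equivariant.

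The action on $Y'$ is proper. Indeed, let $y(a)$ and $c(a)\cdot y(a)$ be arcs that both extend over $a=0$, with $c$ meromorphic. The monodromy of $H$ around $0$ is then trivial along both. It follows that $T^{m\,\mathrm{ord}(c)}=1$, and so $\mathrm{ord}(c)=0$ because $N\neq0$. Hence $[Y'/(G\times\Gm)]$ is a separated Deligne--Mumford stack. Let $Y^\flat$ be its coarse space.

We show that $Y^\flat$ is quasi-projective. A unipotent subgroup of $\mathrm{GL}(H)$ is the stabiliser of a vector in some representation. So there is a finite sum $\mathbb T$ of tensor products of copies of $H$ and $H^*$ such that the only endomorphisms of $H$ annihilating
\[
H^\flat=\ker(N:\mathbb T\to\mathbb T(-1))
\]
are the multiples of $N$. The variation $H^\flat$ on $S$ is admissible and graded-polarisable \cite{Kas}. By Theorem \ref{thm:BBT} and Lemma \ref{lem:gaga}, its period map gives a morphism from $Y'$ to a quasi-projective variety. This morphism is invariant under $G\times\Gm$.

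Consider a smooth curve in one of its fibres. By Griffiths transversality, a tangent vector to the curve is an endomorphism $\vartheta$ of $\Gr_FH$ of degree $-1$. It annihilates $\Gr_FH^\flat$, which by strictness is the kernel of $\Gr_FN$ on $\Gr_F\mathbb T$. Deligne's splitting identifies $(\Gr_FH,\Gr_FN)$ with $(H,N)$. So $\vartheta$ is a multiple of $\Gr_FN$, and the curve lies in a $\Gm$-orbit. The induced morphism on $Y^\flat$ is therefore quasi-finite, and $Y^\flat$ is quasi-projective.

Let $B^\flat$ be the coarse space of $[B'/(G\times\Gm)]$. A power of the Pl\"ucker bundle descends to it, so it is projective over $Y^\flat$. The morphism $B\to B^\flat$ is affine, so $Q\to B^\flat$ is quasi-affine. A power of the line bundle defined by the standard character of $\Gm$ also descends to $B^\flat$. Its local trivialisations give invertible semi-invariant functions of either sign of weight on $B$, and hence on $Q$.
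\end{proof}

\subsection{Statement and proof of the theorem on contact equivalence}

\begin{theorem}\label{thm:contact}
Fix $n$, $\mu$ and a Tjurina spectrum. The variety $\Sigma$ of $k$-jets of germs with these invariants has a geometric quotient by the contact group $K$, and $\Sigma/K$ is a quasi-projective variety. Its points are the isomorphism classes of the corresponding hypersurface singularities.
\end{theorem}
\begin{proof}
It suffices to work in one connected component of the $\mu$-constant stratum. Proposition \ref{prop:K1} gives a quasi-projective geometric quotient $Q=\Sigma/K^1$. The dimension of $f\Omega_f$ is constant on $\Sigma$. If it is zero, then all multiples $cf$ with $c\neq0$ are right equivalent by Lemma \ref{lem:torelli}, and $\Sigma/K=Q$. Otherwise Lemmas \ref{lem:weights} and \ref{lem:Gm} give a quasi-projective geometric quotient $Q/\Gm$. The composition $\Sigma\to Q\to Q/\Gm$ is then a geometric quotient by $K$.
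\end{proof}

\subsection{Appendix}

\subsubsection{Algebraicity of the Hodge-theoretic data}

\begin{lemma}\label{lem:gaga}
Let $g:X\to Y$ be a morphism of varieties with dense image, and let $h:Y\to W$ be a holomorphic map to a variety. If $h\circ g$ is algebraic, then so is $h$.
\end{lemma}
\begin{proof}
The graph of $h$ is the classical closure of the constructible set $(g,hg)(X)$, so it is Zariski closed. A holomorphic map with algebraic graph is algebraic \cite[Proposition 8]{Ser}.
\end{proof}

\begin{lemma}\label{lem:admissible}
The vanishing cohomology is an admissible graded-polarisable variation of mixed Hodge structure on $S$. For every polynomial form $\omega$, the section $\sigma(\omega)$ of $E$ is algebraic.
\end{lemma}
\begin{proof}
The weight filtration and the polarisations are defined by $N$ and by topological pairings \cite[Chapter 10]{He02}, so they are flat and rational. The Hodge filtration is holomorphic by (B3) and (B4), and transversality follows from \eqref{eq:GM}.

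Admissibility is tested on punctured discs, and a small punctured disc lies in one stratum of any given algebraic stratification. By noetherian induction, it therefore suffices to treat a dense open subset of each smooth irreducible subvariety $S^\circ\subseteq S$. Let $\mathbf f$ be the universal polynomial on $\mathbb A^n\times S^\circ$. Since $\mu$ is constant, $\{0\}\times S^\circ$ is open and closed in its critical locus. So the mixed Hodge module of vanishing cycles of $\mathbf f$ has a direct summand supported on $\{0\}\times S^\circ$. After shrinking $S^\circ$, this summand is an admissible variation \cite[Theorem 3.27]{Sa90}. Vanishing cycles commute with restriction to a general slice $\mathbb A^n\times\{f\}$ (\cite{DMST}, \cite[(1.3.11)]{Sa16}). So this variation is $H$.

By Lemma \ref{lem:gaga}, it is also enough to prove that $\sigma(\omega)$ is algebraic on a dense smooth open subset $S^\circ\subseteq S$. Over a dense open subset of $\mathbb A^1\times S^\circ$, the middle cohomology groups of the affine hypersurfaces $\{f=t\}$ form a local system $\mathcal L$. Its algebraic Gauss--Manin connection is regular \cite{Del}, and $\omega/df$ is an algebraic section. Shrink $S^\circ$ so that $t=0$ is the only pole near $\{0\}\times S^\circ$.

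The Deligne extensions along $t=0$ are algebraic. So are the quotient of two of them and its decomposition under $\dd_tt$, and the summands carry regular connections along $S^\circ$. Each coefficient in the expansion of $\omega/df$ is thus an algebraic section for Deligne's structure on the nearby cycles $\psi_t\mathcal L$. Restriction to the Milnor fibres is a morphism of local systems $\psi_t\mathcal L\to H$, hence is algebraic. It sends these coefficients to the components of $\sigma(\omega)$.
\end{proof}

\subsubsection{Quotients by the multiplicative group}

\begin{lemma}\label{lem:Gm}
Let $\Gm$ act on a variety $Q$, and let $\varpi:Q\to B^\flat$ be an invariant quasi-affine morphism to a quasi-projective variety. Assume that, locally over $B^\flat$, the semi-invariant functions of positive weight have no common zero. Then $Q$ has a quasi-projective geometric quotient by $\Gm$.
\end{lemma}
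\begin{proof}
Let $\mathcal A$ be ample on $B^\flat$, and let $q\in Q$. Choose a section $s$ of a power of $\mathcal A$ whose non-vanishing locus $B^\flat_s$ is a sufficiently small affine neighbourhood of $\varpi(q)$. The variety $\varpi^{-1}(B^\flat_s)$ is quasi-affine, so it has a semi-invariant function whose non-vanishing locus is an affine neighbourhood of $q$. Multiplying by a large power of a function of positive weight that does not vanish at $q$, we obtain such a function $\chi$ of positive weight.

Finitely many of these loci, given by pairs $(s_i,\chi_i)$, cover $Q$. After taking powers, the $\chi_i$ have the same weight and the $s_i$ have the same degree. For large $l$, the products $s_i^l\chi_i$ extend to sections of one power of $\varpi^*\mathcal A$, with the same non-vanishing loci as the $\chi_i$. They are invariant once the linearisation is twisted by their common weight. All stabilisers are finite, because each point has a non-vanishing function of non-zero weight. So every point is stable, and \cite[Theorem 1.10]{MFK} applies.
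\end{proof}

\end{document}
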